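\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Half}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\ee}{\varepsilon}

\title{Green's function observables and the trace of L\'evy--Loewner evolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the chordal Loewner chain driven by an arbitrary real L\'evy process is almost surely generated by a c\`adl\`ag path and has locally connected boundary at all times. The path has Hausdorff dimension $\min\{2,1+\kappa/8\}$, where $\kappa$ is the variance of the Brownian part. Its existence was previously known for $\kappa>8$, and for $\kappa<8$ under a regularity assumption on the jumps. The proof uses observables modelled on the SLE Green's function, together with a two-point observable at the critical value $\kappa=8$.
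\end{abstract}

\section{Introduction, set-up, and main results}
\subsection{Introduction}

L\'evy--Loewner evolution is the growing family of hulls obtained by driving the chordal Loewner equation with a real L\'evy process $W$. It retains the domain Markov property of SLE$_\kappa$, which is the case $W=\sqrt\kappa B$, but each jump of $W$ starts a new branch. The model was introduced in \cite{ROKG}, where it was argued that the small-scale behavior is governed by the variance $\kappa$ of the Brownian part; see also \cite{GW}. The first question about such a chain is whether it is traced by a path. In this paper we answer it for every L\'evy process and compute the dimension of the path. We begin with what was known.

For $W=\sqrt\kappa B$ and $\kappa\ne8$ the path was constructed by Rohde and Schramm \cite{RS}, and its dimension was found by Beffara \cite{Bef}. Existence at $\kappa=8$ was obtained from the uniform spanning tree in \cite{LSW} and from the Gaussian free field in \cite{AM}. Neither tool is available when there are jumps. Chen and Rohde \cite{CR} showed that a symmetric stable process gives a c\`adl\`ag path of dimension one, and Guan \cite{Guan} obtained a path for sums of Brownian and stable processes with $\kappa\ne4,8$. The most general result we know of is due to Peltola and Schreuder \cite{PS1}. They prove existence of the path and local connectedness when $\kappa>8$, and when $\kappa<8$ and the jump measure satisfies an Ahlfors regularity condition near the origin. This leaves open general jump measures for $\kappa<8$, as well as $\kappa=8$. For deterministic c\`adl\`ag driving terms both conclusions can fail \cite{PS2}.

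Our approach has a parallel in work of Lawler and Viklund \cite{LV}. They prove convergence of loop-erased random walk using the Green's function as an observable, in a form of Loewner's equation that needs neither a curve nor a continuous driving term. To leading order the observable sees only the mean and variance of a mesoscopic increment of the driving term, so these can be read off from the martingale property. We argue in the opposite direction. On small scales a L\'evy process has the mean and variance of $\sqrt\kappa B$, apart from rare larger jumps. Hence observables of this kind are nearly martingales, however irregular the jump measure is. We take care to use only observables on which a single jump cannot have a large effect in the wrong direction.

The usual way to continue is to prove a power bound for the derivative of the inverse Loewner map. Even without jumps there is no such bound at the tip when $\kappa=8$, or along the boundary when $\kappa=4$ \cite{KMS}. We count instead. We show that a hyperbolic geodesic passes through at most $r^{-o(1)}$ Whitney squares of size at least $r$ on its way to the boundary, without asking at which conformal depths these squares lie. This is enough to bound its length.

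\subsection{Loewner quantities}

Let $W$ be c\`adl\`ag with $W_0=0$. The following facts are standard and do not use continuity of $W$; see \cite{Lbook,PS1,Pom}.
\begin{itemize}
\item For $z\in\Half$ let $g_t(z)=z+\int_0^t 2\,(g_s(z)-W_s)^{-1}ds$, up to the time $T_z$ at which $\Im g_t(z)$ tends to $0$. Put $H_t=\{z:T_z>t\}$ and $K_t=\Half\setminus H_t$. Then $g_t$ maps $H_t$ conformally onto $\Half$. Its inverse $f_t(w)$ is jointly continuous in $t\ge0$ and $w\in\Half$.

\item We have $K_t\subset\{|\Re z|\le\sup_{s<t}|W_s|,\ \Im z\le2\sqrt t\}$. If $K_t$ lies in a disk of radius $\ell$ centered on $\R$, then $2t\le\ell^2$ and $|g_t(z)-z|\le3\ell$.

\item For fixed $z$ we write
\[
Z_t=g_t(z)-W_t,\quad Y_t=\Im Z_t,\quad S_t=\frac{Y_t}{|Z_t|},\quad \Upsilon_t=\frac{Y_t}{|g_t'(z)|},
\]
and $a=1/Z_t$, $I=(\Im a)^2=S_t^2|a|^2$. The functions $Y,\Upsilon$ are continuous, and
\begin{equation}\label{ode}
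\partial_t\log Y_t=-2|a|^2,\qquad \partial_t\log\Upsilon_t=-4I .
\end{equation}

\item Let $R_t(w)=\Im w\,|f_t'(w)|=\Upsilon_t(f_t(w))$. By Koebe's theorem this is within a factor $2$ of the distance from $f_t(w)$ to $\partial H_t$. Also $R_t(w)\le\Im f_t(w)\le((\Im w)^2+4t)^{1/2}$.

\item The approximate tip and its size are
\[
\gamma^y(t)=f_t(W_t+iy),\qquad \hat R_t(y)=R_t(W_t+iy).
\]
\end{itemize}

\subsection{The driving process}

From now on $W$ is a L\'evy process with Gaussian variance $\kappa\ge0$, jump measure $\nu$, and usual filtration $\F_t$. It suffices to prove our results on each bounded time interval $[0,T]$. There, with probability as close to one as we wish, $W$ agrees with the process obtained by deleting all jumps above some fixed size. So in the proofs we assume that $\nu$ has bounded support. Then $m_2=\int x^2\nu(dx)<\infty$, and $W_t$ is the sum of $\mu t+\sqrt\kappa B_t$ and a compensated jump martingale. By Doob's inequality there is $c_0\in(0,1]$ such that
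\begin{equation}\label{stay}
\Prob\Big\{\sup_{s\le c_0x^2}|W_s|\le x\Big\}\ge\frac12,\qquad 0<x\le1 .
\end{equation}
Constants $c,C$ may depend on the law of $W$, on $T$, and on other parameters that have been fixed. A dyadic number is an integer power of $2$.

\subsection{Main results}

\begin{thm}\label{main}
For every real L\'evy process $W$ the following hold almost surely.
\begin{enumerate}
\item[(i)] For every $t\ge0$, $f_t$ extends continuously to $\overline\Half$. Hence $\partial H_t$ and $\mathbb C\setminus H_t$ are locally connected.
\item[(ii)] For every $T$, $\ \sup_{t\le T}\int_0^y|f_t'(W_t+iv)|\,dv\to0$ as $y\to0$.
\item[(iii)] The path $\gamma(t)=f_t(W_t)$ is c\`adl\`ag and generates the chain. That is, for every $t$, $H_t$ is the unbounded component of $\Half\setminus\Gamma_t$, where $\Gamma_t$ is the closure of $\gamma[0,t]$.
\end{enumerate}
\end{thm}

\begin{thm}\label{dim}
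Almost surely, for every $t>0$, $\gamma[0,t]$ has Hausdorff dimension $\min\{2,1+\kappa/8\}$. If $\kappa\ge8$, then $K_t=\Gamma_t\cap\Half$ and this set has positive area.
\end{thm}

Both theorems rest on the following count.

\begin{prop}\label{count}
For every $T$ and $\ee>0$, almost surely, for all sufficiently small $r$,
\[
\sup_{t\le T}\ \sup_{x\in\R}\ \#\{j\ge0:R_t(x+i2^{-j})\ge r\}\le r^{-\ee}.
\]
\end{prop}

We add some comments.
\begin{itemize}
\item No symmetry, moment, or regularity assumption is made on $\nu$.
\item The proof of Theorem~\ref{main} uses only It\^o's formula and classical function theory. In particular it does not assume the existence of SLE$_8$, which is a special case.
\item For $0<\kappa<8$, the lower bound in Theorem~\ref{dim} uses Beffara's theorem \cite{Bef}: almost surely, every initial segment of SLE$_\kappa$ has dimension $1+\kappa/8$.
\end{itemize}

\section{Loewner chains with jumps}
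\subsection{A difference estimate}

Suppose $w,w'$ are at distance at most $\ell$ in the hyperbolic metric $|dw|/\Im w$. The distortion theorem and Harnack's inequality give
\begin{equation}\label{koebe}
\begin{gathered}
R_t(w')\le e^{2\ell}R_t(w),\qquad \Im f_t(w')\le e^{\ell}\Im f_t(w),\\
|f_t(w')-f_t(w)|\le e^{2\ell}R_t(w).
\end{gathered}
\end{equation}
The next lemma is of a familiar type. Like the difference estimates of \cite{LV}, it involves only the capacity of an increment and the displacement of the driving term.

\begin{lemma}\label{diff}
Suppose $s\le t\le s+y^2$ and $|W_t-W_s|\le My$, where $M\ge1$. Then $\hat R_t(y)/\hat R_s(y)$ and $\Im\gamma^y(t)/\Im\gamma^y(s)$ lie between $(CM^4)^{-1}$ and $CM^4$, and
\[
|\gamma^y(t)-\gamma^y(s)|\le CM^4\hat R_s(y).
\]
\end{lemma}

\begin{proof}
Write $f_t=f_s\circ\phi$, where $\phi$ is obtained by running the Loewner equation backward from time $t$ to time $s$. Imaginary parts increase along this flow. So for $w=W_t+iy$ we have $\Im\phi(w)\ge y$, $|\phi(w)-w|\le2y$ and $|\log|\phi'(w)||\le2$. Thus $\phi(w)$ is within hyperbolic distance $2\log M+C$ of $W_s+iy$, and \eqref{koebe} applies.
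\end{proof}

\subsection{Expansion of the observables}

Let $X$ be a smooth function of $Z,Y,\Upsilon$ at one or two points. By It\^o's formula, $X_t-\int_0^t\LL X\,ds$ is a local martingale, where $\LL X=\LL_0X+\J F$. Here $\LL_0X$ is the drift $X$ would have if $W=\sqrt\kappa B$, $F(x)$ is the value $X$ would take if $W$ jumped by $x$, and
\[
\J F=\mu F'(0)+\int[F(x)-F(0)-xF'(0)]\,\nu(dx).
\]
We localize, without further comment, by stopping when an imaginary part becomes small or $|W|$ becomes large. Since $\Re a^2=|a|^2-2I$ and $(\Re a)^2=|a|^2-I$, we have
\begin{align}
\frac{\LL_0|Z|^\beta}{|Z|^\beta}&=\beta\Big[2-\frac\kappa2(1-\beta)\Big]|a|^2+O(I),\label{expZ}\\
\frac{\LL_0(\Upsilon^\chi S^\beta)}{\Upsilon^\chi S^\beta}&=\beta\Big[\frac\kappa2(1+\beta)-4\Big]|a|^2+\Big[4\beta-\kappa\beta-\frac{\kappa\beta^2}2-4\chi\Big]I.\label{expG}
\end{align}
The choice $\chi=\kappa/8-1$, $\beta=8/\kappa-1$, for which \eqref{expG} vanishes, is the Green's function observable of \cite{LV}. The next lemma says that $\J$ is negligible on small scales.

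\begin{lemma}\label{jump}
Let $0<b<1$ and $\ee>0$. There is $C<\infty$ such that the following holds whenever $\rho>0$ and $|v|\le2\rho$. If $F$ is smooth, $F(0)=1$, $F'(0)=bv$, and
\[
0\le F(x)\le(1+vx+3\rho^2x^2)^b,\qquad x\in\R,
\]
then $\J F\le\ee\rho^2+C$. If $F(x)=(1+vx+\rho^2x^2)^b$, then $|\J F|\le\ee\rho^2+C$.
\end{lemma}

\begin{proof}
Let $q=\max\{1,2b\}<2$. For $k\in\{1,3\}$,
\[
|(1+vx+k\rho^2x^2)^b-1-bvx|\le C\min\{|\rho x|^2,|\rho x|^q\}.
\]
This follows from Taylor's formula if $|\rho x|\le1/4$, and by bounding each term otherwise. The $\nu$-integral of the right-hand side is at most $Cm_2\rho^2$, and it is $o(\rho^2)$ as $\rho\to\infty$ by dominated convergence. Finally, $|\mu F'(0)|\le C\rho$.
\end{proof}

For $0<\beta<2$ the lemma applies to $F(x)=|Z\pm x|^\beta/|Z|^\beta$ with $\rho=|a|$. Since $1/F\ge2-F$, with equality to first order at $0$, we also get the one-sided bound
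\begin{equation}\label{inverse}
\J(1/F)\ge-\ee|a|^2-C .
\end{equation}

We will twice use a function $\Phi(u)=(u/(1+u))^b$ of a positive process $u$. Put $\theta=1/(1+u)$ and let $\sigma\,dB$ be the Brownian part of $d\log u$. Then
\begin{gather}
\frac{\LL_0\Phi}{\Phi}=b\theta\,\LL_0\log u+\frac{\sigma^2}2\big[b^2\theta^2-b\theta(1-\theta)\big],\label{phi1}\\
\frac{\Phi(u')}{\Phi(u)}\le\Big(1+\theta\Big(\frac{u'}u-1\Big)\Big)^b,\qquad u'>0.\label{phi2}
\end{gather}
The second line is the concavity of $u/(1+u)$.

\subsection{Reverse-time Loewner chain}

The martingales behind the next lemma come from \cite{RS}, in the form given in \cite{Lrev}. The case $p=1$ is the reverse-time counterpart of the Green's function.

\begin{lemma}\label{reverse}
Let $0<p<2$, $\ee>0$, $\zeta=p-\kappa p^2/8$ and $\lambda=\zeta+\kappa p/4$. For $t\le T+1$ and $0<y\le1$,
\[
\E\big[\hat R_t(y)^\lambda\,(\Im\gamma^y(t))^{\zeta-\ee}\big]\le Cy^{\lambda+\zeta-\ee}.
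\]
\end{lemma}

\begin{proof}
The process $s\mapsto W_t-W_{(t-s)-}$ has the law of $W$ on $[0,t)$. Hence $w\mapsto f_t(W_t+w)-W_t$ has the law of $h_t$, where $\partial_sh_s=-2/(h_s+W_s)$ and $h_0(w)=w$. In this proof only, put $Z_s=h_s(iy)+W_s$ and define $Y,S,a$ accordingly. Then $\partial_s\log|h_s'(iy)|=2\Re a^2$ and $\partial_s\log Y=2|a|^2$. For $X=|h_s'(iy)|^\lambda Y^\zeta S^{-p}$ we get
\[
\frac{\LL_0X}X=\Big(2\lambda-2p-\frac{\kappa p}2\Big)\Re a^2+2(\zeta-p)|a|^2+\frac{\kappa p^2}2(\Re a)^2=0 .
\]
By Lemma~\ref{jump}, $e^{-Cs}Y_s^{-\ee}X_s$ is a positive supermartingale. It starts from $y^{\zeta-\ee}$, and $S\le1$.
\end{proof}

Because of the jumps, a deterministic grid of times does not capture all positions of the tip. We use stopping times instead. For fixed $y\in(0,1]$ let
\[
\TT(r,\eta)=\{t\ge0:\hat R_t(y)\ge r,\ \Im\gamma^y(t)\ge\eta\}.
\]

\begin{lemma}\label{sample}
There are random times $\sigma_1<\dots<\sigma_N$ such that each $t\in\TT(r,\eta)\cap[0,T]$ satisfies $0\le t-\sigma_k\le y^2$ and $|W_t-W_{\sigma_k}|\le y$ for some $k$, and
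\[
\E N\le Cy^{-2}\int_0^{T+1}\Prob\{t\in\TT(cr,c\eta)\}\,dt .
\]
\end{lemma}

\begin{proof}
Let $\sigma_1=\inf\TT(r,\eta)$. Let $\sigma_{k+1}$ be the infimum of those $t>\sigma_k$ in $\TT(r,\eta)$ for which $t-\sigma_k>y^2$ or $|W_t-W_{\sigma_k}|>y$. These are stopping times. Since $W$ is c\`adl\`ag, they belong to $\TT(r,\eta)$ and only a finite number $N$ of them lie in $[0,T]$. By \eqref{stay}, with conditional probability at least $1/2$ given $\F_{\sigma_k}$, $W$ stays within $y$ of $W_{\sigma_k}$ on $[\sigma_k,\sigma_k+c_0y^2)$. In that case this interval precedes $\sigma_{k+1}$, and it lies in $\TT(cr,c\eta)$ by Lemma~\ref{diff}. Summing over $k$ gives the bound.
\end{proof}

\begin{prop}\label{tip}
If $\kappa\ne8$ there is $\alpha=\alpha(\kappa)\in(0,1)$ such that, almost surely,
\[
\sup_{t\le T}\ \sup_{0<y\le1}y^{-\alpha}\hat R_t(y)<\infty .
\]
\end{prop}

\begin{proof}
We have $\lambda+\zeta=2+(p-1)(2-\kappa p/4)$. So we can choose $p$ near $1$ with $\lambda>0$ and $\lambda+\zeta>2$. If $\hat R_t(y)\ge cy^\alpha$, then $cy^\alpha\le\Im\gamma^y(t)\le C$. Lemma~\ref{reverse} therefore gives
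\[
\Prob\{\hat R_t(y)\ge cy^\alpha\}\le Cy^{\lambda+\zeta-\ee-\alpha(\lambda+|\zeta-\ee|)},
\]
and the exponent exceeds $2$ if $\ee,\alpha$ are small. By Lemma~\ref{sample}, the probability that $\TT(y^\alpha,0)$ meets $[0,T]$ decays like a power of $y$. Apply the Borel--Cantelli lemma along dyadic $y$, and then \eqref{koebe}.
\end{proof}

\section{Counting scales along geodesics}

In this section we prove Proposition~\ref{count}. Here is the plan. Take two large Whitney squares on the same geodesic, and follow under the forward flow a point $z$ in the deeper one. We show that the other square leaves a mark on the trajectory of $z$: a time at which $S$ (if $\kappa=8$) or $|Z|$ (if $\kappa\ne8$) is not very small. Squares at very different depths leave their marks at different values of $Y$. A one-point estimate shows that there are few such values.

Fix $T,\Lambda<\infty$ and put $L=\Lambda+2T+2$. Throughout, $r$ is small and dyadic. Let $\G_r$ be the set of points of $(r/100)\mathbb Z^2$ in $[-L,L]\times[r/2,L]$, so that $\#\G_r\le Cr^{-2}$. We call $z\in\G_r$ \emph{active} at time $t$ if
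\[
t\le T,\qquad t<T_z,\qquad \Upsilon_t(z)\ge r/2,\qquad \sup_{s\le t}|W_s|\le\Lambda .
\]
An active point is active at all earlier times and satisfies $|Z_t|\le C$. The use of such a grid is taken from \cite{MSY,Yuan}.

\begin{lemma}\label{grid}
Suppose $\sup_{s\le T}|W_s|\le\Lambda$, $t\le T$, and $w=x+iy$ with $y\le1$. If $|x|>L-1$, then $R_t(w)\le e^{2T}y$. If $|x|\le L-1$ and $R_t(w)\ge r$, then some $z\in\G_r$ is active at time $t$ and has $|g_t(z)-w|\le y/10$.
\end{lemma}

\begin{proof}
In the first case the backward trajectory from $w$ stays at distance at least $1$ from $W$, so $|f_t'(w)|\le e^{2T}$. In the second case $f_t(w)\in[1-L,L-1]\times[r,L-1]$, since the real part of the backward trajectory moves toward $W$. By Koebe's theorem, the image under $f_t$ of the disk of radius $y/10$ about $w$ contains the disk of radius $r/40$ about $f_t(w)$. It therefore contains some $z\in\G_r$, and $\Upsilon_t(z)\ge e^{-2/9}r$ by \eqref{koebe}.
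\end{proof}

\subsection{One point}

With $\alpha$ as in Proposition~\ref{tip}, set
\[
V_t=S_t,\ \ k_0=1056\quad\text{if }\kappa=8;\qquad V_t=|Z_t|,\ \ k_0=2/\alpha\quad\text{if }\kappa\ne8 .
\]
A time $t$ is \emph{marked} for $z$ if $z$ is active at $t$ and $V_t\ge r^{k_0}$. Let $n(z)$ be the number of distinct values of $\lceil\log_2Y_t\rceil$ at marked times.

\begin{lemma}\label{visits}
Let $\ee>0$. Almost surely, for all small $r$, $n(z)\le r^{-\ee}$ for every $z\in\G_r$.
\end{lemma}

\begin{proof}
Choose $\beta\in(0,1)$ with $k_0\beta<\ee$, and with $\beta<1-4/\kappa$ if $\kappa>4$. Then the coefficient of $|a|^2$ in \eqref{expZ} is nonzero. For $\kappa=8$ the coefficient of $|a|^2$ in \eqref{expG} is $4\beta^2>0$. By Lemma~\ref{jump} and \eqref{inverse}, for one choice of sign,
\[
\LL(\pm V^\beta)\ge V^\beta\,(c|a|^2-CI-C).
\]
Let $\tau_*$ be the minimum of $T+1$, $T_z$, and the first time that $\Upsilon\le r/4$ or $|W|>\Lambda+1$. Up to this time $V$ is bounded and, by \eqref{ode}, $\int I\,dt\le C\log(1/r)$. So for every stopping time $\tau$, on $\{\tau<\tau_*\}$,
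\begin{equation}\label{potential}
\E\Big[\int_\tau^{\tau_*}V^\beta|a|^2dt\,\Big|\,\F_\tau\Big]\le C\log(1/r).
\end{equation}

Let $\tau_1$ be the first marked time and $\tau_{k+1}$ the first marked time with $Y\le Y_{\tau_k}/2$. If $n'$ of these are finite, then $n(z)\le2n'$. At time $\tau_k$ apply \eqref{stay} with $x=c_1|Z_{\tau_k}|$, where $c_1\le1/8$ is a constant so small that $x\le1$. With conditional probability at least $1/2$, during the next $c_0x^2$ units of time we have $|Z-Z_{\tau_k}|\le|Z_{\tau_k}|/2$. In that case $Y$ and $\Upsilon$ decrease by a factor at most $e^{1/4}$. Thus the interval precedes $\tau_{k+1}\wedge\tau_*$, and it contributes at least $cr^{k_0\beta}$ to the integral in \eqref{potential}.

It follows that $\E[n'-k+1\mid\F_{\tau_k}]\le M$ on $\{\tau_k<\infty\}$, where $M=\lceil Cr^{-k_0\beta}\log(1/r)\rceil$. Iterating Markov's inequality gives $\Prob\{n'>2M\ell\}\le2^{-\ell}$. Hence $\Prob\{n(z)>r^{-\ee}\}\le r^3$ for small $r$. Sum over $z$ and use the Borel--Cantelli lemma.
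\end{proof}

\subsection{Two points}

Let $z\ne\tilde z$, and use a tilde for the quantities belonging to $\tilde z$. Define
\[
D=|Z-\tilde Z|,\qquad \delta=\frac D{(Y\tilde Y)^{1/2}},\qquad u=\frac{|Z||\tilde Z|}{D^2},\qquad \rho=|a-\tilde a|=\frac1{uD}.
\]
Thus $\delta$ measures the hyperbolic distance between the two points in $H_t$, and $u$ is small when the driving term is much closer to one of them than to the other. The functions $D,\delta$ are continuous, and
\begin{equation}\label{delta}
\partial_t\log D=-2\Re(a\tilde a),\qquad \partial_t\log\delta=\rho^2+4\,\Im a\,\Im\tilde a\ge\rho^2 .
\end{equation}

\begin{lemma}\label{two}
Suppose $\kappa=8$ and let
\[
M_t=\delta_t^{1/64}\Big(\frac{u_t}{1+u_t}\Big)^{1/16}\Upsilon_t\tilde\Upsilon_t .
\]
There is $C$, independent of $z,\tilde z$, such that $e^{-Ct}M_t$ is a local supermartingale on $[0,T_z\wedge T_{\tilde z})$.
\end{lemma}

The proof is a computation, given in Section~\ref{sect:two}.

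\begin{lemma}\label{mark8}
Suppose $\kappa=8$ and let $\delta_*=r^{-528}$. Almost surely the following holds for all small $r$. If distinct $z,\tilde z\in\G_r$ are active at time $t$, with $D_t\le2\tilde Y_t$ and $\delta_t\ge\delta_*$, then $z$ has a marked time $s$ with $\delta_*^{-3}\le Y_s/\tilde Y_t\le\delta_*^3$.
\end{lemma}

\begin{proof}
There are $O(r^{-4})$ pairs, so it is enough to prove the claim for one pair outside an event of probability $O(r^5)$. Since $M_0\le C/r$, Lemma~\ref{two} and the maximal inequality allow us to assume that $M\le r^{-6}$ while both points are active. Then $\delta^{1/4}u/(1+u)\le(4r^{-8})^{16}\le r^{-129}$. So once $\delta$ has reached $\delta_*$, and for as long as both points are active,
\begin{equation}\label{small}
\delta\ge\delta_*\quad\text{and}\quad u\le2r^3(\delta_*/\delta)^{1/4}.
\end{equation}
Let $E$ be the predictable set of times at which \eqref{small} holds for the left limit of $u$. By \eqref{delta},
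\begin{equation}\label{clock}
\int_E\frac{dt}{D^2}=\int_Eu^2\rho^2\,dt\le4r^6\int_{\delta_*}^\infty\Big(\frac{\delta_*}\delta\Big)^{1/2}\frac{d\delta}\delta=8r^6 .
\end{equation}
As $\nu\{|x|\ge D/2\}\le4m_2/D^2$, the expected number of jumps of size at least $D/2$ at times in $E$ is at most $32m_2r^6$. We may assume there are none.

Now let $t$ be as in the statement. Since $\delta_0\le C/r<\delta_*$, there is $s\le t$ with $\delta_s=\delta_*$. On $[s,t]$ we have $u\le1/16$. Hence one of $|Z|/D$, $|\tilde Z|/D$ is at most $1/8$ and the other lies in $[7/8,9/8]$. These ratios have jumps smaller than $1/2$, so they cannot exchange roles. Since $|\tilde Z_t|\ge D_t/2$, the larger one is $|\tilde Z|/D$ throughout. By \eqref{ode} and \eqref{clock}, $\tilde Y_t\le\tilde Y_s\le2\tilde Y_t$.

At time $s$ we have $Y\tilde Y=D^2/\delta_*^2$, $\tilde Y\le2D$, and $Y\le|Z|\le D/8$. Therefore $Y\ge D/(2\delta_*^2)$, which gives $S\ge\delta_*^{-2}=r^{k_0}$. The same relations give $\tilde Y/(4\delta_*^2)\le Y\le\delta_*^2\tilde Y$.
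\end{proof}

For other $\kappa$ the corresponding statement follows from the tip estimate.

\begin{lemma}\label{markother}
Suppose $\kappa\ne8$. Almost surely the following holds for all small $r$. If distinct $z,\tilde z\in\G_r$ are active at time $t$, with $D_t\le2\tilde Y_t$ and $\tilde Y_t<r^{k_0}$, then $z$ has a marked time $s$ at which $Y_s$ is within a factor $2$ of $r^{k_0}Y_t/\tilde Y_t$.
\end{lemma}

\begin{proof}
Constants in this proof may be random. The hyperbolic distance from $\tilde Z$ to $i|\tilde Z|$ is at most $\log(2/\tilde S)$. So while $\tilde z$ is active, \eqref{koebe} and Proposition~\ref{tip} give
\[
r/2\le\tilde\Upsilon\le C\tilde S^{-2}|\tilde Z|^\alpha\le C\tilde S^{-3}\tilde Y^\alpha .
\]
Let $s<t$ be the time when $\tilde Y_s=r^{k_0}=r^{2/\alpha}$. On $[s,t]$ we get $\tilde S\le C\tilde Y^{\alpha/6}\le1/8$. By \eqref{ode}, the integral of $\tilde S|\tilde a|^2$ over $[s,t]$ is at most $Cr^{1/3}$.

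At any time in $[s,t]$ at which $D\le4\tilde Y$, we have $|a|\le2|\tilde a|$ and $|a-\tilde a|\le8\tilde S|\tilde a|$. At such a time, by \eqref{ode} and \eqref{delta},
\begin{align*}
|\partial_t\log(D/\tilde Y)|&=\big|4\tilde I-2\Re[(a-\tilde a)\tilde a]\big|\le20\tilde S|\tilde a|^2,\\
|\partial_t\log(Y/\tilde Y)|&=2\big||a|^2-|\tilde a|^2\big|\le48\tilde S|\tilde a|^2 .
\end{align*}
Integrate backward from $t$. For small $r$ we find that $D\le4\tilde Y$ on all of $[s,t]$, and that $Y/\tilde Y$ changes by a factor less than $2$. Finally $|Z_s|\ge|\tilde Z_s|/2\ge\tilde Y_s=r^{k_0}$, so $s$ is marked.
\end{proof}

\subsection{Proof of Proposition~\ref{count}}

Since $\Lambda$ and $\ee$ are arbitrary, we may assume that $\sup_{s\le T}|W_s|\le\Lambda$ and that $r$ is dyadic. By Lemma~\ref{grid} we may assume $|x|\le L-1$. Let $P$ be the set of indices to be counted, and fix $k\in P$. It suffices to bound the number of $j\in P$ with $j<k$, uniformly in $k$.

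Let $z$ and $\tilde z$ be the grid points that Lemma~\ref{grid} assigns to $x+i2^{-k}$ and $x+i2^{-j}$. They are distinct, and
\[
Y_t\asymp2^{-k},\qquad \tilde Y_t\asymp2^{-j},\qquad 2^{-j}/3\le D_t\le2\tilde Y_t,\qquad \delta_t^2\asymp2^{k-j}.
\]
So Lemma~\ref{mark8} or Lemma~\ref{markother} applies to all but $O(\log(1/r))$ values of $j$. It gives a marked time $s$ for $z$ with
\[
\log_2Y_s=\begin{cases}-j+O(\log(1/r)),&\kappa=8,\\ j-k+k_0\log_2r+O(1),&\kappa\ne8.\end{cases}
\]
Each value of $\lceil\log_2Y_s\rceil$ arises from $O(\log(1/r))$ values of $j$. The count is therefore at most $C(n(z)+1)\log(1/r)$, and Lemma~\ref{visits} completes the proof. \qed

\section{Constructing the path}

We now prove Theorem~\ref{main}. Fix $T$ and $\ee\in(0,1)$, and work on the event $\sup_{s\le T}|W_s|\le\Lambda$. By \eqref{koebe}, the integral of $|f_t'(x+iv)|$ over $v\in[2^{-j-1},2^{-j}]$ is at most $CR_t(x+i2^{-j})$. Group these terms according to their dyadic size and use Proposition~\ref{count}. For all small $r$, all $t\le T$ and all $x$, we get
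\begin{equation}\label{length}
\sup_{j\ge k}R_t(x+i2^{-j})\le r\quad\Longrightarrow\quad\int_0^{2^{-k}}|f_t'(x+iv)|\,dv\le Cr^{1-\ee}.
\end{equation}

\begin{proof}[Proof of (i)]
Fix $t$ and $r$. The points $f_t(x+iy)$ with $|x|\le L-1$, $y\le1$ and $R_t(x+iy)\ge r$ are bounded and at distance at least $r/2$ from $\partial H_t$. They lie in a compact subset of $H_t$, so $y$ is bounded below. Together with Lemma~\ref{grid} this shows that $\sup_xR_t(x+iy)\to0$ as $y\to0$. By \eqref{length}, $f_t(x+iy)$ converges uniformly in $x$. Local connectedness follows from Carath\'eodory's theorem \cite[Theorem 2.1]{Pom}.
\end{proof}

\begin{proof}[Proof of (ii)]
By \eqref{length} it is enough to show that $\sup_{t\le T}\hat R_t(y)\to0$. For $\kappa\ne8$ this is Proposition~\ref{tip}. Suppose $\kappa=8$, $r$ is small and dyadic, and $\hat R_t(y)\ge r$. Lemma~\ref{grid} gives an active $z\in\G_r$ with $|Z_t-iy|\le y/10$, so $t$ is marked for $z$. Since $\G_r$ and all the $n(z)$ are finite, $y$ is bounded below by a positive number independent of $t$.
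\end{proof}

\begin{proof}[Proof of (iii)]
Each $\gamma^y$ is c\`adl\`ag with left limits $f_t(W_{t-}+iy)$. By (ii), $\gamma^y\to\gamma$ locally uniformly. So $\gamma$ is c\`adl\`ag and $\gamma(t-)=f_t(W_{t-})$. Since $\gamma(s)\in\partial H_s$, the set $\Gamma_t$ does not meet $H_t$. It remains to show that $\partial H_t\cap\Half\subset\Gamma_t$, and here we follow \cite{RS}.

Let $O\subset\Half$ be a closed disk centered at a point of $\partial H_t$. As $T_z$ is lower semicontinuous, $s=\min_{z\in O}T_z$ exists and $0<s\le t$. The disk meets both $K_s$ and $H_s$, so it contains some $z_1\in\partial H_s$, and $T_{z_1}=s$. For $s'<s$ put
\[
\ell=\sup_{s'\le v<s}|W_v-W_{s-}|+2\sqrt{s-s'} .
\]
The hull $g_{s'}(K_s\setminus K_{s'})$ contains $g_{s'}(z_1)$ and lies within distance $\ell$ of $W_{s-}$. If $z\in H_s$ is close enough to $z_1$, then $|g_{s'}(z)-W_{s-}|\le2\ell$, and so $|g_s(z)-W_{s-}|\le5\ell$. Letting $s'\uparrow s$, we see that $g_s(z)\to W_{s-}$ as $z\to z_1$ in $H_s$. By (i), $z_1=\gamma(s-)\in\Gamma_t$. Since $O$ can be arbitrarily small, its center is in $\Gamma_t$.
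\end{proof}

\section{Dimension of the path}

Here we prove Theorem~\ref{dim}. The set $\Gamma_t\setminus\gamma[0,t]$ is countable, so we may consider $\Gamma_t$. In the first two subsections $\kappa<8$ and $d=1+\kappa/8$.

For $t\le T$ and small $r$, let $y=y(t,r)$ be the smallest dyadic number with $\hat R_t(y)\ge r$. It exists because of Proposition~\ref{tip} and the bound $\hat R_t(1)\ge e^{-2T}$. Proposition~\ref{tip}, \eqref{koebe} and \eqref{length} show that for each $\ee>0$, almost surely, for all small $r$ and all $t\le T$,
\begin{equation}\label{near}
r^{2/\alpha}\le y\le1,\qquad r\le\hat R_t(y)\le4r,\qquad |\gamma(t)-\gamma^y(t)|\le r^{1-\ee}.
\end{equation}

\subsection{Upper bound}

Fix $\eta>0$ and let $N_y$ be the number in Lemma~\ref{sample}. Lemma~\ref{reverse} with $p=1$, where $\lambda=d$ and $\zeta=2-d$, gives $\E N_y\le Cr^{-d}y^{-\ee}$. By \eqref{near} and Lemma~\ref{diff}, for small $r$ the set $\gamma[0,T]\cap\{\Im z\ge2\eta\}$ is covered by $\sum_yN_y$ disks of radius $Cr^{1-\ee}$. The sum is over dyadic $y\in[r^{2/\alpha},1]$ and has expectation at most $Cr^{-d-2\ee/\alpha}$. So this set has dimension at most $(d+2\ee/\alpha)/(1-\ee)$. Let $\ee,\eta\to0$ and note that $\dim\R=1\le d$.

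\subsection{Lower bound}

If $\kappa=0$ it is enough to note that $\Gamma_t$ contains $f_t(\R)\cap\Half$, and hence a nontrivial continuum. Suppose $0<\kappa<8$ and fix $q\in(0,d)$. As in \cite{Lrev}, we build a measure from a random set of times.

\subsubsection{One step}

Let $Q=\{|w-i|\le1/2\}$. By the distortion theorem there is $A\ge1$ such that $\phi/\phi'(i)$ is $A$-bi-Lipschitz on $Q$ for every univalent $\phi$ on $\Half$. Given a driving term $U$ on $[0,1]$ with inverse maps $f^U$, and an integer $n\ge2$, put
\[
\phi_k(w)=f^U_{k/n^2}(U_{k/n^2}+w/n),\qquad 0\le k<n^2 .
\]
Let $0<r_1<r_2\le1/(2A)$. Call $k$ \emph{good} if $|\phi_k(i)-i|<1/4$ and $r_1<|\phi_k'(i)|<r_2$. Go through the good $k$ in increasing order, and \emph{select} $k$ if $|\phi_k(i)-\phi_l(i)|>2Ar_2$ for every $l$ selected earlier. Whether $k$ is selected depends only on $U$ up to time $k/n^2$. The selected sets $\phi_k(Q)$ lie in $Q$, at mutual distances at least $Ar_2$. Let $N(U)$ be their number, and write $W^{(y)}_s=W_{y^2s}/y$.

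\begin{lemma}\label{onestep}
There are $n,r_1,r_2$ such that $\E N(W^{(y)})\ge2(A/r_1)^q$ for all small $y$.
\end{lemma}

\begin{proof}
Let $N^*(U)$ be the largest number of good points $\phi_k(i)$ with mutual distances greater than $4Ar_2$. Then $N\ge N^*$, and $N^*$ is lower semicontinuous under uniform convergence of $U$. As $y\to0$, $W^{(y)}$ converges in law to $\sqrt\kappa B$. So it suffices to arrange that $\E N^*(\sqrt\kappa B)>2(A/r_1)^q$.

Let $U=\sqrt\kappa B$, with trace $\gamma$. With positive probability $|U|\le1/10$ on $[0,1]$. Then $K_1$ lies in $\{|\Re z|\le1/10\}$ and has radius at least $\sqrt2$, so $\gamma[0,1)$ enters the disk $O=\{|w-i|<1/8\}$. By Beffara's theorem and the Markov property, every segment of $\gamma$ has dimension $d$. Hence $\gamma[0,1)\cap O$ has dimension $d$ with positive probability.

Take $r_1=r^{1+\ee}$ and $r_2=r^{1-\ee}$. For $t<1$ with $\gamma(t)\in O$, let $y$ be as in \eqref{near}, applied to $U$. Put $n=1/y$ and $k=\lfloor tn^2\rfloor$. L\'evy's modulus of continuity lets us use Lemma~\ref{diff} with $M=\log(1/r)$. For small $r$ it follows that $k$ is good and $|\gamma(t)-\phi_k(i)|\le2r_2$.

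Thus $\gamma[0,1)\cap O$ is covered by $\sum_nN^*$ disks of radius $(4A+2)r_2$, where the sum is over dyadic $n\le r^{-2/\alpha}$. With probability bounded below as $r\to0$, this sum is at least $r_2^{\ee-d}$. So for some $n$ we have $\E N^*\ge cr_2^{\ee-d}/\log(1/r)$. Choose $\ee$ with $(1-\ee)(d-\ee)>(1+\ee)q$, and then $r$ small.
\end{proof}

\subsubsection{Sequence of steps}

Let $y_0$ be small and $y_j=y_0n^{-j}$. Divide $[0,y_0^2]$ repeatedly into $n^2$ equal parts, and label the intervals of generation $j$ by words $v$ of length $j$. If the interval $v$ starts at time $t_v$, put
\[
F_v(w)=f_{t_v}(W_{t_v}+y_jw),\qquad U^v_s=(W_{t_v+y_j^2s}-W_{t_v})/y_j .
\]
Then $F_{vk}=F_v\circ\phi_k$, with $\phi_k$ built from $U^v$. We retain the empty word, and we retain $vk$ if $v$ is retained and $k$ is selected for $U^v$. The event that $v$ is retained belongs to $\F_{t_v}$, and $U^v$ is independent of $\F_{t_v}$.

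The retained sets $F_v(Q)$ are nested, and $|F_v'(i)|\ge y_0(r_1/A)^j$. So the sets belonging to different retained children of $v$ are at distance at least $y_0(r_1/A)^{j+1}$. The expected number of retained words of length $m$ is
\[
\Pi_m=\prod_{j<m}\E N(W^{(y_j)})\ge2^m(A/r_1)^{qm}.
\]
Let $\omega_m$ give mass $1/\Pi_m$ to the point $F_v(i)=\gamma^{y_m}(t_v)$ for each of these words. Its total mass has mean one.

For $v$ of length $j<m$, let $X_{vk}$ be the number of retained words of length $m$ that begin with $vk$. If $k<l$, then $X_{vk}$ is $\F_{t_{vl}}$-measurable and $\E[X_{vl}\mid\F_{t_{vl}}]\le\Pi_m/\Pi_{j+1}$. Hence
\[
\sum_{|v|=j}\ \sum_{k\ne l}\E[X_{vk}X_{vl}]\le2n^2\,\Pi_m^2/\Pi_{j+1}.
\]
Sum over $j$. The total mass of $\omega_m$ has second moment at most $1+2n^2$, and
\[
\E\iint_{z\ne w}|z-w|^{-q}\,\omega_m(dz)\,\omega_m(dw)\le2n^2y_0^{-q}.
\]
By the Paley--Zygmund and Markov inequalities, with probability at least $c$ there are infinitely many $m$ for which the mass lies in $[1/2,C]$ and this energy is at most $Cy_0^{-q}$. Here $c,C$ do not depend on $y_0$. Since the atoms tend to zero, a weak limit of these measures is nonzero and has finite $q$-energy. It is carried by $\Gamma_{y_0^2}$, by Theorem~\ref{main}(ii). So $\Prob\{\dim\Gamma_t\ge q\}\ge c$ for every $t>0$. By Blumenthal's zero-one law, almost surely $\dim\Gamma_t\ge q$ for all $t>0$.

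\subsection{The space-filling case}

Suppose $\kappa\ge8$.

\begin{lemma}
For each $z\in\Half$, almost surely on $\{T_z<\infty\}$, $\Upsilon_t\to0$ as $t\uparrow T_z$. Moreover, $T_z\to0$ in probability as $z\to0$.
\end{lemma}

\begin{proof}
Fix $0<r<\Im z$. Let $\tau$ be the minimum of $T$, $T_z$, and the first time that $\Upsilon\le r$ or $|W|>\Lambda$. For the first claim we must show that $\tau<T_z$, that is, $\int_0^\tau|a|^2dt<\infty$. Up to time $\tau$, both $|Z|$ and $\int I\,dt$ are bounded by constants.

For $\ell>0$ apply \eqref{phi1}, \eqref{phi2} and Lemma~\ref{jump} with $u=|Z|^2/\ell^2$, $b=1/8$ and $\rho^2=\theta|a|^2$. Here $\LL_0\log u=(4-\kappa)\Re a^2$ and $\sigma^2=4\kappa(\Re a)^2$. Since $4-\kappa+2\kappa b\le-2$, we get
\[
\LL\Phi\le\Phi\,(-\theta|a|^2/8+CI+C).
\]
As $0\le\Phi\le1$, this gives, uniformly in $\ell$,
\begin{equation}\label{occupation}
\E\int_0^\tau|a|^2\,\mathbf 1\{\ell/2\le|Z|\le\ell\}\,dt\le C .
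\end{equation}
Let $e_t=|\mu a|+\int\min\{|xa|^3,|xa|\}\,\nu(dx)$. Then
\[
\frac{e_t}{|a|^2}=|\mu Z|+\int x^2\min\Big\{\frac{|x|}{|Z|},\frac{|Z|}{|x|}\Big\}\,\nu(dx).
\]
The right-hand side is summable over the dyadic scales of $|Z|\le C$. So \eqref{occupation} implies $\E\int_0^\tau e_t\,dt<\infty$.

Now let $X=\log(\Upsilon/S)\ge\log r$. Then
\[
\LL X=\Big(4-\frac\kappa2\Big)\Re a^2-\mu\Re a+\int\Re[\log(1-xa)+xa]\,\nu(dx)\le C(I+e_t).
\]
Indeed $-\Re a^2\le I$, and the integrand is at most $-\frac12x^2\Re a^2+C|xa|^3$ if $|xa|\le1/2$, and at most $2|xa|$ in general. The local martingale part of $X$ is therefore bounded below by an integrable random variable. Such a local martingale has finite quadratic variation, so $\int_0^\tau(\Re a)^2dt<\infty$. Together with the bound on $\int I\,dt$, this proves the first claim.

For the second, \eqref{expZ} and Lemma~\ref{jump} give $\LL|Z|^{1/4}\le|Z|^{1/4}(-|a|^2/8+CI+C)$. Also $|Z|^{1/4}I\le Y^{1/4}|a|^2=-2\LL Y^{1/4}$. So for large $C_1$ and small $\ell$, the function $\Psi(Z)=|Z|^{1/4}+C_1Y^{1/4}$ satisfies $\LL\Psi\le-1$ when $|Z|\le\ell$. Optional stopping gives $\Prob\{T_z>t\}\le\Psi(z)(t^{-1}+\ell^{-1/4})$, which tends to $0$ with $z$.
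\end{proof}

By the second claim and Fubini's theorem, each $K_t$ with $t>0$ almost surely has positive area. By the first claim and Theorem~\ref{main}(iii), almost every $z$ with $T_z<\infty$ belongs to $\Gamma_{T_z}$. So the open set $K_t\setminus\Gamma_t$ has zero area, and is empty. This completes the proof of Theorem~\ref{dim}.

\section{Proof of Lemma~\ref{two}}\label{sect:two}

Let $\kappa=8$, $b=1/16$, $P=|a\tilde a|$ and $I_2=I+\tilde I$. Since $1/u=\rho^2/P$, we have $\theta=\rho^2/(\rho^2+P)$. From $(a+\tilde a)^2=(a-\tilde a)^2+4a\tilde a$ we get
\begin{equation}\label{algebra}
\theta P=(1-\theta)\rho^2,\qquad |a+\tilde a|^2\ge4P-\rho^2,\qquad \theta|a+\tilde a|^2\le4\rho^2 .
\end{equation}

We first consider the Brownian terms. By It\^o's formula and \eqref{delta},
\[
\LL_0\log u=-2\Re\big[(a-\tilde a)^2\big],\qquad \sigma^2=8\,[\Re(a+\tilde a)]^2 .
\]
Since $\Im a$ and $\Im\tilde a$ have the same sign, $\Re[(a-\tilde a)^2]\ge\rho^2-2I_2$. Also $[\Re(a+\tilde a)]^2\ge|a+\tilde a|^2-2I_2$. By \eqref{algebra}, the term $\sigma^2b^2\theta^2/2$ in \eqref{phi1} is at most $16b^2\theta\rho^2=b\theta\rho^2$. Therefore
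\[
\frac{\LL_0\Phi}\Phi\le-b\theta\rho^2-4b\theta(1-\theta)|a+\tilde a|^2+6bI_2 .
\]
If $\theta\ge1/2$, the first term is at most $-b\rho^2/2$. If $\theta<1/2$, then $P>\rho^2$ and $|a+\tilde a|^2\ge3P$, so the second term is at most $-12b(1-\theta)^2\rho^2\le-3b\rho^2$. In both cases
\[
\LL_0\Phi/\Phi\le-\rho^2/32+I_2 .
\]

Next, a jump of $W$ by $x$ leaves $D,\delta,\Upsilon,\tilde\Upsilon$ unchanged and multiplies $u$ by
\[
|1-x(a+\tilde a)+x^2a\tilde a|\le1-x\Re(a+\tilde a)+x^2\Big(\frac{|a+\tilde a|^2}2+P\Big).
\]
Here we used $|1+w|\le1+\Re w+|w|^2/2$. By \eqref{phi2} and \eqref{algebra}, the jump multiplies $\Phi$ by a factor
\[
F(x)\le(1+vx+3\rho^2x^2)^b,\qquad v=-\theta\Re(a+\tilde a),
\]
where $|v|\le2\rho$ and $F'(0)=bv$. Lemma~\ref{jump} gives $\J F\le\rho^2/64+C$.

Finally, $\partial_t\log\delta\le\rho^2+2I_2$ by \eqref{delta}, and $\partial_t\log(\Upsilon\tilde\Upsilon)=-4I_2$. Adding the four contributions,
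\[
\frac{\LL M}M\le\Big(-\frac{\rho^2}{32}+I_2\Big)+\Big(\frac{\rho^2}{64}+C\Big)+\frac{\rho^2+2I_2}{64}-4I_2\le C .
\]
This proves the lemma. \qed

\begin{thebibliography}{99}
\bibitem{AM} V. Ambrosio and J. Miller, A continuous proof of the existence of the SLE$_8$ curve, arXiv:2203.13805.
\bibitem{Bef} V. Beffara, The dimension of the SLE curves, \emph{Ann. Probab.} 36 (2008).
\bibitem{CR} Z.-Q. Chen and S. Rohde, Schramm--Loewner equations driven by symmetric stable processes, \emph{Comm. Math. Phys.} 285 (2009).
\bibitem{Guan} Q.-Y. Guan, C\`adl\`ag curves of SLE driven by L\'evy processes, preprint, 2007.
\bibitem{GW} Q.-Y. Guan and M. Winkel, SLE and $\alpha$-SLE driven by L\'evy processes, \emph{Ann. Probab.} 36 (2008).
\bibitem{KMS} K. Kavvadias, J. Miller and L. Schoug, Regularity of the SLE$_4$ uniformizing map and the SLE$_8$ trace, preprint, 2021.
\bibitem{Lbook} G. F. Lawler, \emph{Conformally Invariant Processes in the Plane}, Amer. Math. Soc., 2005.
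\bibitem{Lrev} G. F. Lawler, Multifractal analysis of the reverse flow for the Schramm--Loewner evolution, in \emph{Fractal Geometry and Stochastics IV}, Birkh\"auser, 2009.
\bibitem{LSW} G. F. Lawler, O. Schramm and W. Werner, Conformal invariance of planar loop-erased random walks and uniform spanning trees, \emph{Ann. Probab.} 32 (2004).
\bibitem{LV} G. F. Lawler and F. Viklund, The Loewner difference equation and convergence of loop-erased random walk, arXiv preprint, 2016.
\bibitem{MSY} V. Margarint, A. Shekhar and Y. Yuan, On Loewner chains driven by semimartingales and complex Bessel-type SDEs, arXiv preprint.
\bibitem{PS1} E. Peltola and A. Schreuder, Loewner traces driven by L\'evy processes, arXiv preprint.
\bibitem{PS2} E. Peltola and A. Schreuder, On the geometry of locally growing Loewner chains, arXiv:2607.01142.
\bibitem{Pom} Ch. Pommerenke, \emph{Boundary Behaviour of Conformal Maps}, Springer, 1992.
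\bibitem{RS} S. Rohde and O. Schramm, Basic properties of SLE, \emph{Ann. of Math.} 161 (2005).
\bibitem{ROKG} I. Rushkin, P. Oikonomou, L. P. Kadanoff and I. A. Gruzberg, Stochastic Loewner evolution driven by L\'evy processes, \emph{J. Stat. Mech.} (2006).
\bibitem{Yuan} Y. Yuan, Refined regularity of SLE, arXiv:2109.12992.
\end{thebibliography}

\end{document}
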